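# Singular parabolic SPDE with bounded measurable coefficients in space and time: renormalisation and global well-posedness in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness for the singular equation $\partial_tu-\operatorname{div}A\nabla u=-u^p+\xi$ on the torus, with $p$ odd, when $A$ is uniformly elliptic and only bounded and measurable in space and time. The Gaussian noise can be arbitrarily close to the scaling-critical regularity. In particular, we treat the dynamical $\Phi^4_{4-\kappa}$ model for arbitrarily small $\kappa>0$. The counterterms are differential operators of order at most one acting on lower powers of $u$. Schauder estimates and Taylor expansions are unavailable here, and we replace them by a second order localisation theorem in the energy space.

## 1. Introduction

This paper is concerned with the Cauchy problem
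$$
\partial_t u-\operatorname{div}A\nabla u=P(u)+\xi\quad\text{on }\mathbb R_+\times\mathbb T^n,\qquad u(0)=\psi\in L^\infty(\mathbb T^n).\tag{1.1}
$$
The real matrix $A(t,x)$ is measurable and need not be symmetric. We only assume $|A|\le\Lambda$ and $Ay\cdot y\ge\Lambda^{-1}|y|^2$. The nonlinearity $P$ is an odd real polynomial with leading term $-u^p$, $p\ge3$. The noise $\xi$ is a centred stationary Gaussian field. Its covariance is a finite signed measure $\Sigma$ such that, for some $2\le a\le\frac{n+2}2$,
$$
|\Sigma|\big(\{|t|^{1/2}+|x|\le r\}\big)\le C\,r^{n+2-2a}\qquad\forall r>0.\tag{1.2}
$$
This corresponds to regularity just below $-a$ for $\xi$ and $2-a$ for $u$, so $P(u)$ has no classical meaning. The equation is called subcritical when the nonlinearity disappears under rescaling to small scales, that is, when
$$
a<\frac{2p}{p-1}.\tag{1.3}
$$
We show that (1.3) suffices for (1.1) to be renormalisable and globally well posed.

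For instance, $(1-\Delta)^{-\kappa/4}$ applied to space-time white noise has $a=\frac{n+2-\kappa}{2}$. The choices $(n,p)=(4,3)$ and $(3,5)$ then give the $\Phi^4_{4-\kappa}$ and $\Phi^6_{3-\kappa}$ models, for all small $\kappa>0$. The number of divergences to be removed is unbounded as $\kappa\to0$.

Auscher and Portal [2] solved linear parabolic SPDE with bounded measurable coefficients and function-valued noise, and proposed singular noise as the next objective. The existing theories for singular noise are [12, 13] and [10, 15]. For constant coefficients, the full subcritical regime is treated locally in time in [5, 6, 7, 10], and a priori bounds for the cubic equation are proved in [8, 11]. Broux, Singh and Steele [4] extended the local theory to coefficients with sufficiently many derivatives. Hairer and Singh [14] treat $\Phi^4_3$ with rapidly oscillating regular periodic coefficients. Chen and Yang [9] treat Wick renormalised equations on rough metric measure spaces. We know of no result in the literature that reaches the range (1.3) without regularity of $A$.

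The obstruction is that solutions of $L\phi=0$, where $L=\partial_t-\operatorname{div}A\nabla$, are only Hölder continuous with a small exponent. We use this fact, the Gaussian upper bound, and Caccioppoli's inequality, and no further regularity.

### 1.1. Resolvent averages

We separate scales with powers of the resolvents $(1+2^{-k}L)^{-1}$ of the full parabolic operator. Unlike convolutions, they commute with $L$. Operator-adapted averages are a standard tool of harmonic analysis, and were brought to singular equations in [3]. Following Kupiainen [15] and Duch [10], we describe the effect of the scales finer than $2^{-k}$ by a polynomial in the averaged solution, called the effective force.

### 1.2. Localisation of divergent kernels

The fluctuations of the effective force are controlled by the Gaussian Poincaré inequality, an idea we take from [17]. Its expectations diverge. They are sums, over small lengths $r$, of kernels $K$ living at length $r$, and their size can be almost $r^{-2}$. Each $K$ must therefore be replaced by a differential operator, with a relative error $r^2$. For smooth coefficients this is Taylor's formula. Here Nash's estimate only gives $r^\alpha$, and Poincaré's inequality only gives $r$.

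Our main idea is to take one derivative from the function $\phi$ on which $K$ acts, and the other from the test function. We write $\phi(w)-\phi(z)$ as an integral of $\nabla\phi$ and $A\nabla\phi$ along paths from $z$ to $w$, using the equation to move in time. We then let $b$ be the total flux of these paths, weighted by $K$. After subtracting $K(1)\phi+b\cdot\nabla\phi$, the main remainder is bilinear in two gradients, and $L^2$ bounds suffice. This is Theorem 3.1.

### 1.3. The notion of solution

A pathwise solution is a distribution whose averages solve the effective equations up to an error that vanishes at fine scales. We prove uniqueness in this class. The global bound combines a perturbative estimate at fine scales with the maximum principle at one coarse scale, a strategy due to Moinat and Weber [18]; see also [8, 11].

### 1.4. Well-posedness

Let $\xi_\varepsilon$ be the convolution of $\xi$ with $\varepsilon^{-n-2}\chi(t/\varepsilon^2,x/\varepsilon)$, where $\chi\in C_c^\infty$, $\int\chi=1$ and $0<\varepsilon\le1$. Our main result, Theorem 5.5, provides deterministic bounded functions $c_{m,\varepsilon}$ and vector fields $b_{m,\varepsilon}$ such that the weak solutions of
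$$
Lu_\varepsilon=P(u_\varepsilon)+\sum_{m<p,\ m\text{ odd}}\big(c_{m,\varepsilon}+b_{m,\varepsilon}\cdot\nabla\big)(u_\varepsilon^m)+\xi_\varepsilon,\qquad u_\varepsilon(0)=\psi,\tag{1.4}
$$
converge on every bounded time interval, with all moments. The limit is independent of $\chi$, and the estimates depend on $A$ only through $\Lambda$.

In contrast with [4], the counterterms at a point depend on $A$ through its propagator, and not through a jet of $A$ at that point. In contrast with [2], we work on the torus and $A$ is deterministic. A random $A$ independent of $\xi$ is covered by conditioning. We do not treat noise rougher than white noise.

### 1.5. Summary

The proof has three parts:

- a deterministic localisation theorem (Theorem 3.1);
- stochastic estimates for effective forces of all orders (Theorem 4.2);
- a global deterministic solution theory (Proposition 5.4).

*Notation.* We write $z=(t,x)$, $w=(s,y)$, $|z-w|=|t-s|^{1/2}+|x-y|$ and $D=n+2$. For integers $k\ge0$ we set $\mu_k=2^{-k}$ and $r_k=\mu_k^{1/2}$. We extend $A$ by the identity for $t<0$. Unless stated otherwise, implicit constants are independent of the scales and of $\varepsilon$, and depend on $A$ only through $\Lambda$.

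## 2. Review on propagators and resolvents

We use three classical facts; see [1, 19] and [16, Chapter III]. They also hold for the adjoint $L^*$, with time reversed.

First, the propagator $\Gamma(t,s)$ of $L$ has a kernel with integral $1$ in each space variable, and
$$
0\le\Gamma(z;w)\lesssim\min(1,t-s)^{-n/2}e^{-c|x-y|^2/(t-s)}.\tag{2.1}
$$
Second, on the cylinders $Q_r=(t-r^2,t]\times B(x,r)$, weak solutions satisfy
$$
\Big(\frac1{|Q_r|}\int_{Q_r}|\nabla\phi|^2\Big)^{1/2}\lesssim r^{-1}\sup_{Q_{2r}}|\phi|+r\sup_{Q_{2r}}|L\phi|.\tag{2.2}
$$
Third, there is $\alpha\in(0,1)$ such that, if $\phi$ and $L\phi$ are bounded on $(-\infty,T]\times\mathbb T^n$, then for every $\ell>0$,
$$
|\phi(z)-\phi(w)|\lesssim(|z-w|/\ell)^\alpha\big(\|\phi\|_\infty+\ell^2\|L\phi\|_\infty\big).\tag{2.3}
$$

Let $J_k=(1+\mu_kL)^{-1}$. Its $l$-th power is the operator with kernel
$$
\mathbf 1_{t>s}\,\frac{(t-s)^{l-1}}{(l-1)!\,\mu_k^l}\,e^{-(t-s)/\mu_k}\,\Gamma(z;w).
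$$
These operators commute, are positive, preserve constants, and are contractions on $L^\infty$ and on $L^1_tL^\infty_x$. They are causal: the output at time $t$ depends only on the input up to time $t$.

Set $N=2D$ and $S_k=J_k^N$. For $j\ge k$ and $\theta=\mu_j/\mu_k$, the resolvent identity gives
$$
S_k=B_{k,j}S_j,\qquad B_{k,j}=\big(\theta+(1-\theta)J_k\big)^N,\qquad B_{k,j}B_{j,l}=B_{k,l}.\tag{2.4}
$$
Write $B_j=B_{j-1,j}$. Since $1-J_j=\mu_jJ_jL$ and $1-\frac12(1+J_{j-1})=\mu_jJ_{j-1}L$, we have
$$
1-B_j^3=\mu_jC_jL,\qquad1-B_j^2=\mu_jC_j'L,\qquad1-S_j=\mu_jC_j''L.\tag{2.5}
$$
Here $C_j,C_j',C_j''$ are fixed polynomials without constant term in $J_{j-1}$ or $J_j$. Each of them, and also $S_j$, satisfies
$$
\|C_jg(t)\|_\infty\lesssim\int_{-\infty}^t\mu_j^{-1}\Big(1+\frac{t-s}{\mu_j}\Big)^{-2}\|g(s)\|_\infty\,ds.\tag{2.6}
$$

We shall work with causal $m$-linear operators
$$
K(h_1,\dots,h_m)(z)=\int K(z;w_1,\dots,w_m)\prod_lh_l(w_l)\,dw.
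$$
For $m=0$, $K$ is a function. Homogeneous polynomial maps are identified with their symmetric kernels, and $K(h)$ means $K(h,\dots,h)$.

Put $\omega_k^\nu(z,w)=r_k^{-D}(1+|z-w|/r_k)^{-\nu}$. We write $K=O_k(M)$ if
$$
|K(z;w_1,\dots,w_m)|\le C_\nu M\prod_l\omega_k^\nu(z,w_l)\qquad\text{for every }\nu.
$$
For a random kernel, $K=O_k^\Omega(M)$ means that $\|K(z;w)\|_{L^q(\Omega)}=O_k(M)$ for every $q<\infty$. The best constants are seminorms on kernels. In the estimates below, each seminorm of the output is controlled by finitely many seminorms of the inputs, so these estimates are also continuity statements.

By (2.1), $J_k^l=O_k(1)$ for $l\ge D/2$, and $C_kS_k=O_k(1)$. We often use
$$
\omega_k^\nu(z,w)\le(1+|z-z'|/r_k)^\nu\,\omega_k^\nu(z',w).\tag{2.7}
$$
It implies the *substitution rule*: inserting an $O_k(M')$ operator into one argument of an $O_k(M)$ operator produces an $O_k(MM')$ operator. The same holds for $O_k^\Omega$, by Hölder's inequality.

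**Lemma 2.1.** *Let $j\ge k$, $\theta=\mu_j/\mu_k$ and $K=O_j(1)$. Define $T_{k,j}K=B_{k,j}K(B_{k,j}\,\cdot\,,\dots,B_{k,j}\,\cdot\,)$. Then*
$$
T_{k,j}K=O_k(1),\qquad T_{k,j}K-S_kK(S_k\,\cdot\,,\dots,S_k\,\cdot\,)=O_k(\theta).
$$
*The first estimate remains true if $B_{k,j}$ is omitted in one of the arguments. All of this also holds for $O^\Omega$.*

*Proof.* By (2.4), the operators $B_{k,j}$, $S_k$ and $\theta^{-1}(B_{k,j}-S_k)$ are dominated by a multiple of the positive operator
$$
\widehat B=S_k+\sum_{l=1}^N\theta^{l-1}J_k^{N-l}.
$$
It therefore suffices to prove the first estimate with $\widehat B$ in place of $B_{k,j}$.

By (2.1), the operators $J_k^l$, $0\le l\le N$, and their adjoints have bounded moments of all orders in $|z-w|/r_k$. We claim that, for $\nu>D$, $\widehat B$ and its adjoint map $\omega_j^\nu(\cdot,w)$ to a function $\lesssim\omega_k^\nu(\cdot,w)$. For $l\le D$ this holds because $J_k^{N-l}=O_k(1)$. For $l>D$, use $\theta^{l-1}\omega_j^\nu\le\omega_k^\nu$, the moment bounds and (2.7).

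Applying the claim in each argument bounds the kernel by $\widehat B[\prod_l\omega_k^\nu(\cdot,w_l)](z)$, which is $\lesssim\prod_l\omega_k^\nu(z,w_l)$.

If one argument $w_0$ is left untouched, there is an additional factor $\omega_j^{\nu'}(\cdot,w_0)$, with $\nu'$ as large as we wish. Use (2.7) to recentre the other factors at $w_0$, apply the claim to this factor, and recentre at $z$. The random case follows by Minkowski's inequality. ∎

## 3. Localisation of kernels in the energy space

A *local force* is a finite sum $F(\phi)=\sum_m(c_m+b_m\cdot\nabla)(\phi^m)$ with bounded measurable coefficients. We set $[F]_k(h)=S_kF(S_kh)$. By (2.4), $T_{k,j}[F]_j=[F]_k$.

**Theorem 3.1.** *(i) One has $[(c+b\cdot\nabla)\phi^m]_k=O_k(\|c\|_\infty+r_k^{-1}\|b\|_\infty)$.*

*(ii) Let $K=O_j(1)$ be symmetric and $m$-linear, and put $c_K=K(1)$. There is a vector field $b_K$, linear in $K$ and with $\|b_K\|_\infty\lesssim r_j$, such that for all $k\le j$,*
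$$
T_{k,j}K-[c_K\phi^m]_k=O_k(r_j/r_k),\tag{3.1}
$$
$$
T_{k,j}K-[(c_K+b_K\cdot\nabla)\phi^m]_k=O_k(r_j^2/r_k^2).\tag{3.2}
$$
*Estimate (3.1) also holds for $O^\Omega$.*

*Proof.* The case $m=0$ follows from Lemma 2.1 with $b_K=0$, so let $m\ge1$. We evaluate kernels at a fixed point $(w_0;w_1,\dots,w_m)$. Put $\phi_0=S_k(w_0;\cdot)$, $\phi_l=S_k(\cdot;w_l)$ for $l\ge1$, and
$$
\phi_l^\sharp=|\phi_l|+r_k|\nabla\phi_l|+\mu_k|L\phi_l|,
$$
with $L^*$ in place of $L$ when $l=0$.

**Step 1: Integrals with at most two gradients.** Since $\mu_kLS_k=J_k^{N-1}-S_k$, the first and third terms of $\phi_l^\sharp$ are $\lesssim\omega_k^\nu(\cdot,w_l)$. By (2.2), the quadratic mean of $\phi_l^\sharp$ over a cylinder of radius $r_k$ containing $z$ is $\lesssim\omega_k^\nu(z,w_l)$.

Let $\hat\phi_l=\phi_l^\sharp$ for at most two indices, and $\hat\phi_l=|\phi_l|$ for the others. Apply the Cauchy–Schwarz inequality on each cylinder of a covering with bounded overlap, and use (2.7). For every $\nu$ we obtain $M$ such that, for all space-time shifts $v_l$,
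$$
\int\prod_{l=0}^m\hat\phi_l(z+v_l)\,dz\lesssim\Big(1+\frac{\max_l|v_l|}{r_k}\Big)^M\prod_{l=1}^m\omega_k^\nu(w_0,w_l).\tag{3.3}
$$
The kernel in (i) is $\int\phi_0\,(c+b\cdot\nabla)(\phi_1\cdots\phi_m)$, so (i) follows.

**Step 2: A formula for increments.** We use weighted spatial means, as in Struwe's proof of the Poincaré inequality for solutions [21]. Let $\vartheta$ be a smooth probability density supported in $B(0,r_j)\subset\mathbb R^n$, with $\|\nabla\vartheta\|_1\lesssim r_j^{-1}$. For a weak solution $\phi$ put $\bar\phi(t,x)=\int\vartheta(y')\phi(t,x+y')\,dy'$. Then
$$
\phi(t,x+y)-\bar\phi(t,x)=\int\!\!\int_0^1\vartheta(y')\,(y-y')\cdot\nabla\phi\big(t,x+y'+\lambda(y-y')\big)\,d\lambda\,dy',
$$
$$
\partial_t\bar\phi(t,x)=\int\big[-\nabla\vartheta(y')\cdot(A\nabla\phi)(t,x+y')+\vartheta(y')L\phi(t,x+y')\big]dy'.
$$
Let $v=(\tau,y)$ with $y\in[-\frac12,\frac12)^n$, and set $\langle v\rangle=1+|v|/r_j$. Pass from $\phi(z)$ to $\bar\phi(t,x)$, then to $\bar\phi(t+\tau,x)$, then to $\phi(z+v)$. For almost every $z$ this gives
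$$
\phi(z+v)-\phi(z)=\int(\nabla\phi,A\nabla\phi)(z+v')\cdot\pi_v(dv')+\int L\phi(z+v')\,\pi_v'(dv').\tag{3.4}
$$
The $\mathbb R^{2n}$-valued measure $\pi_v$ and the real measure $\pi_v'$ do not depend on $z$ or $\phi$. They are supported in $\{\langle v'\rangle\lesssim\langle v\rangle\}$. Their total variations are $\lesssim r_j\langle v\rangle^2$ and $\lesssim\mu_j\langle v\rangle^2$, respectively.

The same formula holds for $L^*$, up to signs and with $A$ transposed. Hence, for $0\le l\le m$,
$$
|\phi_l(z+v)-\phi_l(z)|\lesssim\frac{r_j}{r_k}\int\phi_l^\sharp(z+v')\,\bar\pi_v(dv'),\tag{3.5}
$$
where $\bar\pi_v=r_j^{-1}|\pi_v|+\mu_j^{-1}|\pi_v'|$ has mass $\lesssim\langle v\rangle^2$.

**Step 3: Proof of (ii).** By Lemma 2.1, we may replace the kernel of $T_{k,j}K$ by
$$
\int\phi_0(z)\,K(z;z+v_1,\dots,z+v_m)\prod_{l=1}^m\phi_l(z+v_l)\,dv\,dz.
$$
Write each $\phi_l(z+v_l)$ as $\phi_l(z)$ plus an increment, and expand the product. The term without increments is the kernel of $[c_K\phi^m]_k$.

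To estimate another term, we bound $|K|$ by $\prod_lr_j^{-D}\langle v_l\rangle^{-\nu'}$. We apply (3.5) to one or two increments and the triangle inequality to the rest. We then integrate in $z$ by (3.3). The integrals in $v$ are bounded if $\nu'$ is large enough. Terms with one increment are thus $O_k(r_j/r_k)$, and terms with at least two are $O_k(r_j^2/r_k^2)$. This proves (3.1). Only the size of $K$ was used, so Minkowski's inequality gives the random version.

For (3.2), it remains to examine the terms with exactly one increment. Let $K_1(z;w)$ be the integral of $K$ over all arguments but one, and let $\Phi_l=\prod_{l'\ne l}\phi_{l'}$, the index $l'=0$ included. By symmetry, the $l$-th term is
$$
\int\Phi_l(z)\,K_1(z;z+v)\,\big(\phi_l(z+v)-\phi_l(z)\big)\,dv\,dz.
$$
Insert (3.4). The part containing $L\phi_l$ is $O_k(\mu_j/\mu_k)$, by (3.3).

In the other part, replace $\Phi_l(z)$ by $\Phi_l(z+v')$. The error is a sum of terms containing one increment of some $\phi_{l'}$ with $l'\ne l$, together with the factor $r_j|\nabla\phi_l|\le(r_j/r_k)\phi_l^\sharp$. By (3.5) and (3.3), it is $O_k(r_j^2/r_k^2)$.

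After the translation $z\mapsto z-v'$, what is left equals $\int\Phi_l\,b_K\cdot\nabla\phi_l$, where
$$
b_K=b'+A^{\mathsf T}b'',\qquad(b',b'')(z)=\iint K_1(z-v';z-v'+v)\,\pi_v(dv')\,dv.
$$
This field is independent of $k$ and $l$, and $|b_K|\lesssim r_j$. Summing over $l$ gives the kernel of $[b_K\cdot\nabla\phi^m]_k$. ∎

## 4. Effective forces and stochastic estimates

From now on we fix exponents
$$
a-2<\sigma<\frac2{p-1},\qquad\gamma=\frac{\sigma+2}{2p},\qquad\delta=1-(p-1)\gamma.
$$
This is possible by (1.3), and gives $0<\sigma<1$, $\delta>0$ and $\sigma/2<\gamma$. We also fix an irrational number $\beta\in(\frac a{2p},\gamma)$ and an integer $I>p\gamma/\delta$.

### 4.1. Effective forces

Let $\zeta$ be a function that vanishes for $t<0$ and is bounded on bounded time intervals. Put $F^1(\phi)=P(\phi)+\zeta$. Let $F^2,\dots,F^I$ be deterministic local forces containing only odd degrees $m<p$.

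For $1\le i\le I$ we define polynomial maps $\mathbf F_k^i$ ($k\ge0$), $\mathbf H_j^i$ and $\tilde{\mathbf F}_j^i=\mathbf F_j^i+\mathbf H_j^i$ ($j\ge1$) by
$$
\tilde{\mathbf F}_j(g)=\mathbf F_j\big(g+\mu_jC_jS_j\tilde{\mathbf F}_j(g)\big)\quad\text{modulo }\lambda^{I+1},\tag{4.1}
$$
$$
\mathbf F_k^i=[F^i]_k+\sum_{j>k}T_{k,j}\mathbf H_j^i.\tag{4.2}
$$
Here $\mathbf F_j=\sum_i\lambda^i\mathbf F_j^i$ and $\tilde{\mathbf F}_j=\sum_i\lambda^i\tilde{\mathbf F}_j^i$, with $\lambda$ a formal variable. A second superscript $m$ denotes the homogeneous part of degree $m$.

By (4.1), $\mathbf H_j^1=0$, and $\mathbf H_j^{i,m}(g)$ is a fixed finite linear combination of terms
$$
\mathbf F_j^{i_0,m_0}(g,\dots,g,y_1,\dots,y_d),\qquad y_l=\mu_jC_jS_j\tilde{\mathbf F}_j^{i_l,m_l}(g),\tag{4.3}
$$
with $d\ge1$, $i=\sum_{l=0}^di_l$ and $m=\sum_{l=0}^dm_l-d$. Only orders less than $i$ occur in (4.3), so this is a definition by induction on $i$.

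We denote by $\partial$ the derivative with respect to $\zeta$, with $F^2,\dots,F^I$ held fixed. It is viewed as a kernel with one more argument.

**Lemma 4.1.** *The series (4.2) converge. The values of the kernels are continuous polynomials in $\zeta$, and (4.2) can be differentiated term by term. For $t\le T$, with constants depending on the forces and on $T$, the kernels $K_j=\mathbf H_j^{i,m}$ and $K_j=\mathbf F_j^{i,m}-[F^{i,m}]_j$ satisfy*
$$
K_j=O_j(1),\qquad K_j(1)=O(r_j),\qquad\partial K_j=O_j(r_j).\tag{4.4}
$$
*If $\zeta$ is random and $\sup_z\|\zeta(z)\|_{L^q(\Omega)}<\infty$ for all $q$, then (4.4) holds for all times in the sense of $O^\Omega$.*

*Proof.* By causality, we may suppose that $\zeta$ is bounded. Assume (4.4) at orders less than $i$. Together with Theorem 3.1(i), this shows that at those orders $\mathbf F_j$ and $\tilde{\mathbf F}_j$ are $O_j(r_j^{-1})$. Their values at $1$ are $O(1)$, and their derivatives $\partial$ are $O_j(1)$.

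In (4.3), therefore, $y_l=O_j(r_j)$, while $y_l(1)$ and $\partial y_l$ are of size $\mu_j$. The substitution rule gives (4.4) for $\mathbf H_j^{i,m}$.

By (3.1), $T_{k,j}\mathbf H_j^{i,m}=O_k(r_j/r_k)$. Its value at $1$ is $O(r_j)$, and its derivative is $O_k(r_j)$ by Lemma 2.1. These bounds are summable over $j>k$, uniformly for $\zeta$ in bounded sets, which completes the induction. The proof for $O^\Omega$ is identical. ∎

Define
$$
e(i,m)=i(p-1)+1-m,\qquad\rho(i,m)=i-1-\beta\,e(i,m).
$$
In (4.3) we have
$$
e(i,m)=\sum_{l=0}^de(i_l,m_l),\qquad\rho(i,m)=d+\sum_{l=0}^d\rho(i_l,m_l).\tag{4.5}
$$
Hence only components with $e\ge0$ occur. Those with $e=0$ are built from $-\phi^p$ alone, so they do not depend on $\zeta,F^2,\dots,F^I$. We also record that
$$
\rho(i,m)+p\beta=(i-1)\big(1-(p-1)\beta\big)+m\beta.\tag{4.6}
$$

### 4.2. Renormalisation

**Theorem 4.2.** *Let $\zeta=\mathbf 1_{t>0}\xi_\varepsilon$. One can choose $F^2,\dots,F^I$, depending on $\varepsilon$, so that uniformly in $\varepsilon$,*
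$$
\mathbf F_k^{i,m}=O_k^\Omega\big(\mu_k^{\rho(i,m)}\big),\qquad\partial\mathbf F_k^{i,m}=O_k^\Omega\big(\mu_k^{\rho(i,m)+p\beta}\big),\tag{4.7}
$$
*and likewise for $\mathbf H_k^{i,m}$. For fixed $k$, the kernels $\mathbf F_k^{i,m}$ and $\mathbf H_k^{i,m}$ converge in the seminorms of $O_k^\Omega$ as $\varepsilon\to0$. The convergence is uniform in $A$ for given $\Lambda$, and the limits do not depend on $\chi$.*

*Proof.* We argue by induction on $i$, after a preliminary estimate.

**Step 1: Fluctuations.** Let $Z$ be a continuous polynomial in the restriction of $\xi_\varepsilon$ to a compact set, with derivative kernel $\partial Z(w)$. Pisier's inequality [20, Theorem 2.2] states that
$$
\|Z-\mathbb EZ\|_{q}\le\frac\pi2\Big\|\int\partial Z(w)\,\xi_\varepsilon'(w)\,dw\Big\|_{q},
$$
where $\xi_\varepsilon'$ is an independent copy of $\xi_\varepsilon$ and $\|\cdot\|_q$ is the norm of $L^q(\Omega)$. Condition on $\xi_\varepsilon$ and use Minkowski's inequality. For $q\ge2$ we get
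$$
\|Z-\mathbb EZ\|_q^2\lesssim\iint\|\partial Z(w)\|_q\,\|\partial Z(w')\|_q\,|\Sigma_\varepsilon(w-w')|\,dw\,dw',
$$
where $\Sigma_\varepsilon$ is the covariance of $\xi_\varepsilon$.

This covariance satisfies (1.2) uniformly in $\varepsilon$. That is clear for $r\ge\varepsilon$. For $r<\varepsilon$ it follows from the bound $|\Sigma_\varepsilon(z)|\lesssim\varepsilon^{-2a}$ for $|z|\le\varepsilon$. Summing over dyadic annuli, we find
$$
\iint\omega_k^\nu(z,w)\,\omega_k^\nu(z,w')\,|\Sigma_\varepsilon(w-w')|\,dw\,dw'\lesssim r_k^{-2a}\le\mu_k^{-2p\beta}.
$$
So, for kernels $K$ whose values are such polynomials,
$$
\partial K=O_k^\Omega(M)\quad\Longrightarrow\quad K-\mathbb EK=O_k^\Omega(M\mu_k^{-p\beta}).\tag{4.8}
$$

**Step 2: Order one.** For $m\ge1$, $\mathbf F_k^{1,m}$ is deterministic and $O_k(1)$, while $\rho(1,m)\le0$. For $m=0$, we have $\mathbf F_k^{1,0}=S_k\zeta$ and $\rho(1,0)=-p\beta$, so (4.7) follows from (4.8).

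By (2.3) for $L^*$, the functions $\mathbf 1_{s>0}S_k(z;\cdot)$ are equicontinuous under translations in $L^2$, uniformly in $z$ and $A$. Since $\mathbb E\,\xi(f)^2\lesssim\|f\|_{L^2}^2$, the convergence statement follows.

**Step 3: Choice of the counterterms.** Let $i\ge2$, assume the theorem at lower orders, and write $\rho=\rho(i,m)$. By (4.3), (4.5) and the substitution rule, $\mathbf H_j^{i,m}$ satisfies (4.7) and converges as $\varepsilon\to0$. Put
$$
K_j=\mathbb E\,\mathbf H_j^{i,m}=O_j(\mu_j^\rho).
$$
All our maps change sign under $(g,\zeta)\mapsto(-g,-\zeta)$. Hence $K_j=0$ for even $m$, and we set $F^{i,m}=0$ in that case.

For odd $m$, (4.6) gives $\rho>-1$. Moreover $\rho\notin\{0,-\frac12\}$, because $\beta$ is irrational. Using Theorem 3.1 at scale $j$, define
$$
\mathrm{Loc}_j=\begin{cases}0&\text{if }\rho>0,\\ c_{K_j}\phi^m&\text{if }-\frac12<\rho<0,\\ (c_{K_j}+b_{K_j}\cdot\nabla)\phi^m&\text{if }-1<\rho<-\frac12,\end{cases}
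\qquad F^{i,m}=-\sum_{j\ge1}\mathrm{Loc}_j.
$$
For fixed $\varepsilon$, Lemma 4.1 gives $\|c_{K_j}\|_\infty+\|b_{K_j}\|_\infty\le C_\varepsilon r_j$. Thus $F^{i,m}$ is a local force. It vanishes for $m\ge p$, since then $\rho>0$ by (4.6).

**Step 4: The estimates.** By (4.2),
$$
\mathbf F_k^{i,m}=\sum_{j>k}T_{k,j}\big(\mathbf H_j^{i,m}-K_j\big)+\sum_{j>k}\big(T_{k,j}K_j-[\mathrm{Loc}_j]_k\big)-\sum_{1\le j\le k}[\mathrm{Loc}_j]_k,\tag{4.9}
$$
where the last two sums are absent for even $m$.

By Lemma 2.1, $\partial T_{k,j}\mathbf H_j^{i,m}=O_k^\Omega(\mu_j^{\rho+p\beta})$, and $\rho+p\beta>0$ by (4.6). Summing over $j>k$ proves the second bound in (4.7). By (4.8), the terms of the first sum in (4.9) are $O_k^\Omega(\mu_j^{\rho+p\beta}\mu_k^{-p\beta})$.

By Lemma 2.1 and Theorem 3.1(ii), the terms of the second sum are $O_k(\mu_j^{\rho+\varkappa}\mu_k^{-\varkappa})$. Here $\varkappa=0,\frac12,1$ in the three cases, so that $\rho+\varkappa>0$.

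By Theorem 3.1(i), the terms of the third sum are $O_k(\mu_j^\rho)$ in the second case, and $O_k(\mu_j^{\rho+1/2}\mu_k^{-1/2})$ in the third. Now the exponent of $\mu_j$ is negative.

All three sums are therefore geometric and of size $\mu_k^\rho$, which proves (4.7).

Finally, each term of (4.9) is the image of $\mathbf H_j^{i,m}$ under a continuous linear map that does not depend on $\varepsilon$ or $\chi$. The bounds above are summable and uniform in $\varepsilon$ and $A$. The convergence statement follows by dominated convergence. ∎

### 4.3. Enhanced noise

Fix $T>0$. Put $G_k^{i,m}=S_k\mathbf F_k^{i,m}$ and $\tilde G_k^{i,m}=S_k\tilde{\mathbf F}_k^{i,m}$, with $\tilde G_0^{i,m}=0$. Let $G_k$ and $\tilde G_k$ be the sums of these maps over $i\le I$ and $m$. They preserve the property of vanishing for $t<0$. By (4.1) and (4.2),
$$
G_{j-1}(h)=B_j^2\tilde G_j(B_jh),\qquad G_j\big(g+\mu_jC_j\tilde G_j(g)\big)=\tilde G_j(g)+E_j(g),\tag{4.10}
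$$
where $E_j$ collects the terms of total order greater than $I$ in the multilinear expansion of the left side.

For a kernel $K$, and for the family $\mathbb G$ of all components with $e\ge1$, define
$$
|K|_k=\sup_{z\in[0,T]\times\mathbb T^n}\int|K(z;w)|\prod_l\Big(1+\frac{t-s_l}{\mu_k}\Big)^2dw,
$$
$$
\|\mathbb G\|=\sum_{k}\ \sum_{i\le I,\ e(i,m)\ge1}\mu_k^{1-i+\gamma e(i,m)}\big(|G_k^{i,m}|_k+|\tilde G_k^{i,m}|_k\big).
$$

**Definition 4.3.** A *classical enhanced noise* is a family $\mathbb G$ of finite norm constructed from some $\zeta,F^2,\dots,F^I$ as above. An *enhanced noise* is a limit in norm of classical ones.

The identities (4.10) persist for enhanced noises, on $[0,T]$ and for inputs vanishing for $t<0$. With $\mathfrak n=1+\|\mathbb G\|$, we have
$$
|G_k^{i,m}|_k+|\tilde G_k^{i,m}|_k\lesssim\mu_k^{i-1}(\mathfrak n\mu_k^{-\gamma})^{e(i,m)}.\tag{4.11}
$$
For the deterministic components with $e=0$, this is contained in (4.7).

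**Corollary 4.4.** *The families $\mathbb G_\varepsilon$ of Theorem 4.2 are bounded and converge in $L^q(\Omega)$, for every $q<\infty$, to an enhanced noise $\mathbb G$ independent of $\chi$. The bounds and the convergence are uniform in $A$.*

*Proof.* Let $Y(z)$ be the integral in the definition of $|\mathbf F_k^{i,m}|_k$. By (4.7), $\|Y(z)\|_q\lesssim\mu_k^\rho$ for all $z$. By Jensen's inequality,
$$
\mathbb E|G_k^{i,m}|_k^q\lesssim\int\sup_{z\in[0,T]\times\mathbb T^n}\omega_k^\nu(z,z')\ \mathbb EY(z')^q\,dz'\lesssim r_k^{-D}\mu_k^{\rho q}.
$$
The same holds for $\tilde G$. The $k$-th term of $\|\mathbb G_\varepsilon\|$ thus has $L^q$ norm $\lesssim\mu_k^{\gamma-\beta-D/(2q)}$, which is summable for large $q$. The same computation applied to differences gives convergence for each $k$. We conclude by dominated convergence. ∎

## 5. Existence, uniqueness, and regularity of pathwise solutions

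In this section, solutions live on $(-\infty,T]\times\mathbb T^n$ and vanish for $t<0$. Constants may depend on $T$.

### 5.1. Pathwise solutions

The initial value acts as the source $\delta_0\otimes\psi$. Its image under $S_j^2$ is
$$
\Psi_j(t)=\mathbf 1_{t>0}\,\frac{t^{2N-1}e^{-t/\mu_j}}{(2N-1)!\,\mu_j^{2N}}\,\Gamma(t,0)\psi.
$$
We have $\Psi_{j-1}=B_j^2\Psi_j$ and $\|\Psi_j\|_{L^1_tL^\infty_x}\le\|\psi\|_\infty$.

**Definition 5.1.** Let $\mathbb G$ be an enhanced noise. A *pathwise solution* with data $(\mathbb G,\psi)$ is a sequence
$$
h_j(t)=\int_0^t\Gamma(t,s)f_j(s)\,ds,\qquad f_j\in L^1_tL^\infty_x,\qquad f_{j-1}=B_j^2f_j,
$$
such that $\|h\|_\sigma:=\sup_jr_j^\sigma\|h_j\|_\infty<\infty$, and such that the remainders $R_j=f_j-G_j(h_j)$ satisfy
$$
\|R_j-\Psi_j\|_{L^1_tL^\infty_x}\to0\qquad(j\to\infty).\tag{5.1}
$$

One should think of $h_j$ as $S_j^2u$, as the next two lemmas make precise.

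Let $\mathcal C^{-\sigma}$ be the space of distributions on $\{t<T\}$ with finite norm $\sup r^\sigma|\langle u,\varphi\rangle|$. The supremum runs over $r\le1$ and test functions $\varphi$ supported in a cylinder of radius $r$, with $|\varphi|+r|\nabla\varphi|+r^2|\partial_t\varphi|\le r^{-D}$.

**Lemma 5.2.** *If $h_{j-1}=B_j^2h_j$ and $\|h\|_\sigma<\infty$, then $h_j$ converges to a distribution $u$, and $\|u\|_{\mathcal C^{-\sigma}}\lesssim\|h\|_\sigma$.*

*Proof.* By (2.5), $h_j-h_{j-1}=\mu_jL\phi_j$ with $\phi_j=C_j'h_j$, and $|\phi_j|+\mu_j|L\phi_j|\lesssim\|h_j\|_\infty$. Integrating by parts and using (2.2), we get
$$
|\langle h_j-h_{j-1},\varphi\rangle|\lesssim(r_j/r)\|h_j\|_\infty\qquad\text{for }r_j\le r.
$$
Since $\sigma<1$, these terms sum to $\lesssim r^{-\sigma}\|h\|_\sigma$. The term $\langle h_k,\varphi\rangle$ with $r_k\approx r$ obeys the same bound. ∎

**Lemma 5.3.** *Let $\mathbb G$ be a classical enhanced noise and $F=F^1+\dots+F^I$. The problem $Lu=F(u)$, $u(0)=\psi$ has a bounded weak solution on $[0,T]$. For every such solution, $h_j=S_j^2u$ is a pathwise solution, and it converges to $u$.*

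*Proof.* Constants may depend on $F$ and $u$ in this proof.

**Step 1: Existence.** Write $F(\phi)=F_0(z,\phi)+F_1(z,\phi)\cdot\nabla\phi$. Choose $M\ge\|\psi\|_\infty$ with $\pm F_0(z,\pm M)\le0$. For $v\in L^2$, let $\bar v$ be its truncation to $[-M,M]$, and solve
$$
Lu=F_0(z,\bar v)+F_1(z,\bar v)\cdot\nabla u,\qquad u(0)=\psi.
$$
By the energy estimate, the map $v\mapsto u$ is continuous on $L^2$ and has relatively compact range. Schauder's theorem gives a fixed point. Testing with $(\pm u-M)_+$ and applying Gronwall's lemma shows that $|u|\le M$.

**Step 2: Bounds on $f_j$.** A bounded weak solution solves a linear equation with bounded drift and bounded source. Its oscillation on $Q_{2r}(t,x)$ is thus $\lesssim(r/\sqrt t)^\alpha$ for $t\ge8r^2$, after decreasing $\alpha$ if necessary [16, Chapter III]. We use Caccioppoli's inequality in that case, and the local energy estimate from time $0$ otherwise. This gives, for $r\le1$ and $0<t\le T$,
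$$
\frac1{|Q_r|}\int_{Q_r(t,x)}|\nabla u|\lesssim r^{\alpha-1}(t+r^2)^{-\alpha/2}\le r^{-1}.\tag{5.2}
$$
Hence $\|S_jF(u)(t)\|_\infty\lesssim r_j^{\alpha-1}t^{-\alpha/2}$. By Duhamel's formula, $f_j=Lh_j=S_j^2F(u)+\Psi_j$. Therefore
$$
\|f_j\|_{L^1_tL^\infty_x}\lesssim r_j^{\alpha-1}.
$$
The $h_j$ are uniformly bounded, and converge to $u$ locally uniformly in $t>0$. It remains to check (5.1).

**Step 3: The remainder.** Put $u_j=S_j^3u$ and $\mathbf D_j=\sum_i(\mathbf F_j^i-[F^i]_j)$. Then
$$
R_j-\Psi_j=S_j^2\big(F(u)-F(u_j)\big)-S_j\mathbf D_j(h_j).
$$
Compare $h_j$ with the constant $u(z)$. By (4.4),
$$
|\mathbf D_j(h_j)(z)|\lesssim r_j+\int_{s\le t}\omega_j^\nu(z,w)\,|h_j(w)-u(z)|\,dw.
$$
This is bounded, and tends to $0$ locally uniformly in $t>0$. So $S_j\mathbf D_j(h_j)\to0$ in $L^1_tL^\infty_x$.

The difference $F(u)-F(u_j)$ is a sum of terms $(c+b\cdot\nabla)(\Pi\,(u-u_j))$, with $\Pi$ a polynomial in $u$ and $u_j$. By (2.5),
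$$
u-u_j=\sum_{l>j}\mu_lS_lC_lf_l.
$$
The partial sums $u_l-u_j$ converge boundedly. They also converge weakly in $L^2_tH^1_x$, by the energy estimate, since $Lu_l$ is bounded in $L^1_tL^2_x$.

For $l\ge j$, the means of $|\nabla\Pi|$ on cylinders of radius $r_l$ are $\lesssim r_l^{-1}$, by (5.2) for $u$ and (2.2) for $u_j$. Together with Theorem 3.1(i), this shows that the operator
$$
g\mapsto S_l\big[(c+b\cdot\nabla)(\Pi\,S_lg)\big]
$$
is $O_l(r_l^{-1})$. Since $S_j^2=S_jB_{j,l}S_l$, we conclude that
$$
\|S_j^2(F(u)-F(u_j))\|_{L^1_tL^\infty_x}\lesssim\sum_{l>j}r_l^{-1}\mu_l\,r_l^{\alpha-1}\lesssim r_j^\alpha.\qquad∎
$$

### 5.2. Global estimates

**Proposition 5.4.** *For every enhanced noise $\mathbb G$ and every $\psi\in L^\infty$ there is a unique pathwise solution. It satisfies*
$$
\|h\|_\sigma\le C\big(1+\|\mathbb G\|+\|\psi\|_\infty\big)^C.\tag{5.3}
$$
*The map $(\mathbb G,\psi)\mapsto h$ is Lipschitz for $\|\cdot\|_\sigma$ on bounded sets.*

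*Proof.* Let $\eta\in(0,1)$ be a small constant. Implicit constants are independent of $\eta$ in the estimates used to choose it. Given $k\ge1$, put, for $j\ge k$,
$$
V=(\eta/\mu_k)^{1/(p-1)},\qquad W_j=2^{\gamma(j-k)}V,\qquad\eta_j=\mu_jW_j^{p-1}=2^{-\delta(j-k)}\eta.
$$
Call $k$ *admissible* if
$$
\mathfrak n\mu_k^{-\gamma}\le\eta V\qquad\text{and}\qquad\|\psi\|_\infty\le\eta^2V.
$$
Since $\gamma<1/(p-1)$, these conditions hold for all $k\ge k_0$, where $2^{k_0}$ is polynomially bounded in $\mathfrak n+\|\psi\|_\infty$.

For a pathwise solution $h$, consider the property
$$
\|h_j\|_\infty\le W_j\quad\text{for all }j\ge k.\tag{$\mathrm P_k$}
$$
It holds for large $k$, because $\|h_j\|_\infty\le\|h\|_\sigma\,\mu_j^{-\gamma}$ and $\mu_k^\gamma V\to\infty$. We shall propagate it down to $k_0$.

**Step 1: The remainders.** Assume that $k$ is admissible and that $(\mathrm P_k)$ holds. We use the norm
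$$
\|g\|_*=\sup_{t\le T}\int_{t-\mu_k}^t\|g(s)\|_\infty\,ds.
$$
The operators $B_j$ are contractions for it. By (2.6), for $j\ge k$,
$$
\mu_j\|C_jg\|_\infty\lesssim\|g\|_*,\qquad\text{and likewise for }C_j',\ C_j'',\ S_j.\tag{5.4}
$$
By (4.11), for $j\ge k$,
$$
\big(|G_j^{i,m}|_j+|\tilde G_j^{i,m}|_j\big)W_j^m\lesssim W_j^p\,\eta_j^{i-1}.\tag{5.5}
$$

For $j>k$, put
$$
g_j=B_jh_{j-1},\qquad h_j'=g_j+\mu_jC_j\tilde G_j(g_j),\qquad\tilde R_j=f_j-\tilde G_j(g_j).
$$
By (5.5), $\|h_j'\|_\infty\lesssim W_j$ and $\|E_j(g_j)\|_*\lesssim\tau_j$, where
$$
\tau_j=\mu_kW_j^p\eta_j^I\le\eta^2V\,2^{-(I\delta-p\gamma)(j-k)}.
$$
Since $g_j=B_j^3h_j$, (2.5) gives $h_j=g_j+\mu_jC_jf_j$. Thus $h_j-h_j'=\mu_jC_j\tilde R_j$, and (4.10) yields
$$
R_{j-1}=B_j^2\tilde R_j,\qquad\tilde R_j=R_j+\mathcal A_j\tilde R_j+E_j(g_j),\tag{5.6}
$$
where
$$
\mathcal A_j=\int_0^1DG_j\big(h_j'+\lambda(h_j-h_j')\big)\,d\lambda\;\mu_jC_j.
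$$

By (5.5), and thanks to the time weight in $|\cdot|_j$, the operator $\eta_j^{-1}\mathcal A_j$ satisfies (2.6). Hence $\|\mathcal A_jg\|_*\lesssim\eta_j\|g\|_*$. For small $\eta$ it follows that
$$
\|R_{j-1}\|_*\le\|\tilde R_j\|_*\le(1+C\eta_j)\big(\|R_j\|_*+C\tau_j\big).
$$
The sequences $\eta_j$ and $\tau_j$ decay geometrically, and $\limsup_j\|R_j\|_*\le\|\psi\|_\infty$ by (5.1). Iterating, we get
$$
\|R_j\|_*\le\|\tilde R_{j+1}\|_*\lesssim\eta^2V\qquad(j\ge k).\tag{5.7}
$$
Inserting this into (5.6) and using (5.1) again gives
$$
\|R_j-\Psi_j\|_*\lesssim\sum_{l>j}(\eta_l\,\eta^2V+\tau_l).\tag{5.8}
$$

**Step 2: From $(\mathrm P_k)$ to $(\mathrm P_{k-1})$.** By (2.5), $h_j-h_{j-1}=\mu_jC_j'(G_j(h_j)+R_j)$. So (5.4), (5.5) and (5.7) give, for $j>k$,
$$
\|h_j-h_{j-1}\|_\infty\lesssim\eta_jW_j+\eta^2V,\qquad\text{hence}\qquad\|h_j-h_k\|_\infty\lesssim\eta W_j.\tag{5.9}
$$
In the same way, $\phi=S_kh_k$ satisfies $\|h_k-\phi\|_\infty\lesssim\eta V$.

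We have $L\phi=S_k(G_k(h_k)+R_k)$. The component $(i,m)=(1,p)$ contributes $-S_k^3(\phi^p)$. All other contributions are $O(\eta V^p)$:

- the remaining components of order one, by (4.11) and admissibility;
- the components of order $i\ge2$, by (5.5);
- the term $S_kR_k$, by (5.4), (5.7) and $\mu_k^{-1}\eta^2V=\eta V^p$.

In particular, $\|\phi\|_\infty\le V$ and $\|L\phi\|_\infty\lesssim V^p$. Apply (2.3) with $\ell^2=V^{1-p}=\mu_k/\eta$ to obtain
$$
|\phi(z)-\phi(w)|\lesssim\eta^{\alpha/2}V\,(|z-w|/r_k)^\alpha.
$$
The operator $S_k^3$ is $O_k(1)$ and preserves constants. Therefore
$$
L\phi=-\phi^p+g,\qquad\|g\|_\infty\lesssim\eta^{\alpha/2}V^p.
$$
Since $\phi(0)=0$, testing with $(\pm\phi-\|g\|_\infty^{1/p})_+$ gives $\|\phi\|_\infty\lesssim\eta^{\alpha/(2p)}V$.

For small $\eta$, we conclude that $\|h_j\|_\infty\le W_j/2$ for all $j\ge k$. Also $\|h_{k-1}\|_\infty\le\|h_k\|_\infty\le V/2$. Replacing $k$ by $k-1$ divides $V$ by less than $2$, so $(\mathrm P_{k-1})$ holds.

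By downward induction, $(\mathrm P_k)$ holds for every admissible $k$. Take $k=k_0$. Since $\eta_jW_j\le V^p\mu_j^{1-p\gamma}=V^pr_j^{-\sigma}$, summing (5.9) proves (5.3).

**Step 3: Stability and uniqueness.** Let $\bar h$ be a pathwise solution with data $(\bar{\mathbb G},\bar\psi)$, and let $k$ be admissible for both sets of data. Fix $t\le T$ and restrict all norms of functions to times at most $t$, which causality permits. Put
$$
\mathfrak d=\|\mathbb G-\bar{\mathbb G}\|+\|\psi-\bar\psi\|_\infty,\qquad\Theta(t)=\sup_{j\ge k}W_j^{-1}\|h_j-\bar h_j\|_\infty\le2,
$$
and $\Xi=\Theta(t)+\mathfrak d$.

The differences of the kernels satisfy (5.5) with an extra factor $\mathfrak d$. By multilinearity, the differences of $G_j(h_j)$, $h_j'$, $\mathcal A_j$ and $E_j(g_j)$ obey the bounds of Step 1 with an extra factor $\Xi$. Subtract the two copies of (5.6) and iterate as before, using (5.7). Since $\eta V\ge1$, we get
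$$
\|R_j-\bar R_j\|_*\lesssim\mathfrak d+\eta^2V\,\Xi\lesssim\eta V\,\Xi.\tag{5.10}
$$
As in (5.9), it follows that
$$
\|(h_j-\bar h_j)-(h_{j-1}-\bar h_{j-1})\|_\infty\lesssim(\eta_jW_j+\eta V)\,\Xi.\tag{5.11}
$$
Duhamel's formula on intervals of length $\mu_k$ gives
$$
\|h_k-\bar h_k\|_\infty\le V\Theta(t-\mu_k)+\|f_k-\bar f_k\|_*\le V\Theta(t-\mu_k)+C\eta V\,\Xi.
$$
Adding these estimates, we find $\Theta(t)\le\Theta(t-\mu_k)+C\eta(\Theta(t)+\mathfrak d)$. For small $\eta$,
$$
\Theta(t)\le2\Theta(t-\mu_k)+\mathfrak d.
$$
Since $\Theta$ vanishes for $t\le0$, we obtain $\Theta(T)\le2^{1+T/\mu_k}\mathfrak d$. Summing (5.11) now gives $\|h-\bar h\|_\sigma\le C(k)\,\mathfrak d$. This proves uniqueness and the Lipschitz estimate.

**Step 4: Existence.** Approximate $\mathbb G$ by classical enhanced noises, and fix $k$ admissible for all of them. Lemma 5.3 provides pathwise solutions. By Step 3, they form a Cauchy sequence for $\|\cdot\|_\sigma$. By (5.10), the functions $f_j=G_j(h_j)+R_j$ form a Cauchy sequence in $L^1_tL^\infty_x$ for each $j\ge k$, and hence for all $j$. The uniform bound (5.8) passes to the limit and implies (5.1). ∎

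### 5.3. Main result

**Theorem 5.5.** *Let $A$, $P$ and $\xi$ be as in the Introduction, assume (1.3), and let $a-2<\sigma<\frac2{p-1}$. There are deterministic bounded measurable $c_{m,\varepsilon}$ and $b_{m,\varepsilon}$ on $\mathbb R_+\times\mathbb T^n$ such that the following holds for every $T>0$, $\psi\in L^\infty(\mathbb T^n)$ and $1\le q<\infty$.*

1. *Almost surely, Problem (1.4) has a unique bounded weak solution $u_\varepsilon$ on $[0,T]$, and*
$$
\sup_{0<\varepsilon\le1}\|u_\varepsilon\|_{L^q(\Omega;\mathcal C^{-\sigma})}\le C_q\,(1+\|\psi\|_\infty)^C.
$$
2. *As $\varepsilon\to0$, $u_\varepsilon$ converges in $L^q(\Omega;\mathcal C^{-\sigma})$ to a limit $u$ that does not depend on the mollifier.*
3. *Almost surely, $u$ is the distribution associated with the unique pathwise solution with data $(\mathbb G,\psi)$, where $\mathbb G$ is given by Corollary 4.4. It is a locally Lipschitz function of $(\mathbb G,\psi)$.*

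*The constants and the speed of convergence depend on $A$ only through $\Lambda$.*

*Proof.* Let $c_{m,\varepsilon}$ and $b_{m,\varepsilon}$ be the coefficients of $F^2+\dots+F^I$ in Theorem 4.2. They do not depend on $T$ or $\psi$.

By Corollary 4.4, $\mathbb G_\varepsilon$ is almost surely a classical enhanced noise. Lemma 5.3 gives the existence of $u_\varepsilon$, and together with Proposition 5.4 it gives uniqueness. The moment bound follows from (5.3), Lemma 5.2 and Corollary 4.4.

Define $u$ from $(\mathbb G,\psi)$ by Proposition 5.4 and Lemma 5.2. On the event $\{\|\mathbb G\|+\|\mathbb G_\varepsilon\|\le M\}$, use the Lipschitz estimate. On its complement, use (5.3) and Chebyshev's inequality. This gives
$$
\mathbb E\|u_\varepsilon-u\|_{\mathcal C^{-\sigma}}^q\le C_{M,\psi}\,\mathbb E\|\mathbb G_\varepsilon-\mathbb G\|^q+C_\psi M^{-1}.
$$
Let $\varepsilon\to0$ and then $M\to\infty$. By Corollary 4.4, the convergence is uniform in $A$ and the limit is independent of $\chi$. ∎

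**Remark 5.6.** The renormalisation does not suppress the noise. Let $X$ solve $LX=\xi$, $X(0)=0$; it corresponds to the sequence $f_j=G_j^{1,0}$. By (5.3) and (5.5),
$$
\mu_j\|G_j(h_j)-G_j^{1,0}\|_\infty\le C\,r_j^{2\delta-\sigma}
$$
with a random constant $C$. The argument for (5.9), followed by that of Lemma 5.2, shows that $u-X\in\mathcal C^{-\sigma'}$ for every $\sigma'>\max(0,\sigma-2\delta)$. If $a>2$ and $\sigma$ is close to $a-2$, one can take $\sigma'<a-2$.

**Remark 5.7.** The transport terms in (1.4) are introduced only for expectations with $\rho<-\frac12$, that is, for divergences of order greater than one in units of length. We do not determine for which $A$ and $\xi$ they can be omitted.
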